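\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\mbb}{\textsc{Mixed Borda Branching}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diag}{diag}

\title{Ranked Delegations for Liquid Democracy\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In liquid democracy with ranked delegations, each voter either votes or ranks
some possible delegates, and a delegation rule decides where the voting weight
ends up. Utke and Schmidt-Kraepelin showed that \mbb{} is anonymous, confluent
and copy-robust, and computed it in time $\Ot(n^7)$ for $n$ voters.

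We compute the voting weights under this rule to relative error $\eps$ in
expected time $\Ot(m\log(1/\eps))$, where $m$ is the size of the delegation
graph, and exactly in expected time $\Ot(mn)$. If each voter names a bounded
number of delegates, the exact bound matches the size of the output up to
logarithmic factors. Both bounds follow from a theorem on arbitrary Markov
chains: all entries of a stationary distribution, or of the solution of a
directed Laplacian system with nonnegative right-hand side, can be approximated
to relative error $\eps$ in time $\Ot(m\log(1/\eps))$. No assumption on the
mixing time or the condition number is needed.
\end{abstract}

\section{Introduction}

Liquid democracy lets a voter pass her vote to someone she trusts, who may pass
it on. Since such delegations can run into cycles, voters may be asked to rank
several delegates. A \emph{delegation rule} then assigns the weight of the
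delegating voters to those who cast a vote \cite{BDG}. Utke and
Schmidt-Kraepelin \cite{US} proved that anonymity, confluence and
copy-robustness are compatible only if weight may be split. They achieve all
three with \mbb, which averages over the min-cost branchings of the delegation
graph. Their main theorem computes this rule in polynomial time, with a bound
of $\Ot(n^7)$.

The rule is also the limit, as $\zeta\to0$, of a random walk that follows an
edge of rank $c$ with probability proportional to $\zeta^c$. This suggests
using a fast solver for directed Laplacian systems. There are two obstacles.
\begin{enumerate}
\item[(i)] \emph{Traps.} Consider a path $v_1,\dots,v_k$ on which every later
voter ranks $v_1$ first and her successor second. The walk needs
$\zeta^{-\Omega(k)}$ steps to reach the end, and $2^{\Omega(k)}$ steps even if
the two ranks are tied. Known solvers are nearly linear only if the logarithm
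of this number is small.
\item[(ii)] \emph{Small probabilities.} If two such paths start at $v_1$ and
end at different casting voters, the outcome is decided by the ratio of two
exponentially small probabilities. Hence even a rough outcome depends on tiny
quantities being known to small \emph{relative} error.
\end{enumerate}

\paragraph{Our Contribution}
We overcome both obstacles for all digraphs, at a polylogarithmic cost.
\begin{itemize}
\item We approximate the voting weights in time $\Ot(m\log(1/\eps))$ and
compute them exactly in time $\Ot(mn)$. The whole assignment takes time
$\Ot(mn^2)$. For bounded out-degree, the two exact bounds are optimal up to
logarithmic factors (Theorem~\ref{thm:main}).
\item We obtain the bound $\Ot(m\log(1/\eps))$ for entrywise approximation of
stationary distributions and of solutions of directed Laplacian systems, with
arbitrary floating-point weights (Theorem~\ref{thm:balance} and
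Corollary~\ref{cor:laplace}). To our knowledge, an almost linear bound for
entrywise approximation was known only for symmetric systems.
\end{itemize}
The proof has three steps. Section~\ref{sec:tame} handles small probabilities
in the absence of traps, Section~\ref{sec:traps} removes traps, and
Section~\ref{sec:precision} makes the dependence on $\log(1/\eps)$ nearly
linear. The algorithms are randomized, but their output is always correct. A
known solver is used as a black box, and its arithmetic is charged at unit
cost, as in the paper that provides it. If every bit operation is counted, all
our bounds hold with an extra factor $m^{o(1)}$. The result marked
($\bigstar$) shows this and is proved in the appendix.

\paragraph{Related Work}
\emph{Liquid democracy and branchings.} The random walk rule appears in
\cite{Brill}. Its equivalence with \mbb{} is proved in \cite{US}, and the same
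object is the directed power watershed of semi-supervised learning \cite{FDH}.
Hayashi and Iwata \cite{HI} count min-cost arborescences with $O(n^\omega)$
arithmetic operations, where $\omega$ is the matrix multiplication exponent.
Betz and Le Roux \cite{BL} find the stable states of a perturbed Markov chain
in cubic time.

\emph{Linear systems.} Directed Laplacian systems can be solved to normwise
error $\eps$ in time $m\polylog(m\kappa/\eps)$, where $\kappa$ is a condition
number \cite{C16,C17,C18,AJSS}. Ghadiri, Nguyen and Yang \cite{GNY} obtain
entrywise error in time $mn^{1+o(1)}\polylog(\kappa/\eps)$ for polynomially
bounded integer weights. They also invert such matrices entrywise in time
$\Ot(n^{\omega+1/2})$, and in time $\Ot(n^3)$ for floating-point weights.
Farfan, Ghadiri and Yang \cite{FGY} reach $m^{1+o(1)}$ for symmetric systems.
General systems take $\Ot(mn\log(\kappa/\eps))$ bit operations \cite{Kelner},
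and systems with small integer entries can be solved exactly with
$\Ot(n^\omega)$ bit operations \cite{Storjohann}.

\emph{Techniques.} Algorithm~\ref{alg:sweep} is a block version of the push
method \cite{ACL}. Its decreasing threshold comes from \cite{GNY}, and the idea
of localizing the work by a low-diameter cover comes from \cite{FGY}. Our cover
adapts the overlapping recursion of Haeupler, Jiang and Saranurak \cite{HJS}
and Li \cite{Li} from shortest paths to sums over all walks. Its construction
borrows the sampling of light nodes from \cite{BNW} and the growing of balls
around sets from \cite{ABC}. The removal of traps is a form of state
elimination \cite{GTH}, inspired by the reduction of min-cost arborescences to
few shortest path computations \cite{FO}. Spanning tree coordinates for badly
scaled networks go back at least to \cite{Vavasis}, and exact solving by
numerical refinement is used in \cite{Wan}.

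\section{Preliminaries}\label{sec:prelim}

For a digraph or a square matrix with index set $V$, let $n=|V|$, let $m\ge2$
be $n$ plus the number of edges or nonzero entries, and let
$\ell=\lceil\log_2m\rceil$. Inequalities between vectors or matrices are
entrywise. We write $y\approx_\eps x$ if $e^{-\eps}x\le y\le e^\eps x$, and
call $y$ an \emph{$\eps$-approximation} of $x$. Throughout, $0<\eps\le1/2$.

Numbers are given in binary floating point, with exponents of absolute value at
most $W$. The notation $\Ot$ hides factors polynomial in $\log m$, $\log W$ and
$\log\log(1/\eps)$. Thus weights as small as $2^{-\mathrm{poly}(m)}$ cost
nothing extra.

\medskip\noindent\textbf{Trees and Markov chains.}
Let $G$ be a loopless digraph with positive edge weights $w$. Its random walk
leaves a node along an edge chosen with probability proportional to its weight.
The weight of an edge set is the product of its edge weights, and the weight of
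a family of edge sets is the sum of their weights.

Suppose every node reaches the set $S$ of sinks, and let $N=V\setminus S$. A
\emph{branching} is an acyclic choice of one outgoing edge for each node of
$N$. Let $\mathcal B$ be the set of branchings, and $\mathcal B_{v,s}$ the set
of those in which $v$ reaches $s$. Let $A^w_{v,s}$ be the probability that the
walk from $v$ is absorbed at $s$. Then $A^w=L^{-1}w_{NS}$. Here $w_{NS}$ holds
the weights of the edges from $N$ to $S$, and the \emph{Laplacian}
$L\in\mathbb R^{N\times N}$ has the weighted out-degrees on its diagonal and
the entries $-w(u,v)$ elsewhere.

Suppose instead that $G$ is strongly connected, and fix a node $\rho$. The
\emph{balancing vector} is the unique $x$ with $x_\rho=1$ for which the edge
flows $x_uw(u,v)$ form a circulation. If $w$ gives the transition probabilities
of a Markov chain, with loops deleted, then $x$ is proportional to the
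stationary distribution. Let $\mathcal T_v$ be the set of spanning in-trees
with root $v$.

\begin{lemma}[Markov chain tree theorem \cite{LR}]\label{lem:tree}
In these two settings, $A^w_{v,s}=w(\mathcal B_{v,s})/w(\mathcal B)$ and
$x_v=w(\mathcal T_v)/w(\mathcal T_\rho)$, respectively.
\end{lemma}

Consequently, replacing $w$ by an $\eta$-approximation replaces $A^w$ and $x$
by $2n\eta$-approximations. We refer to this as \emph{stability}; see also
\cite{OC}. It allows us to round weights to $O(\log(m/\eps))$ significant bits.

\medskip\noindent\textbf{Tame matrices.}
For a nonnegative matrix $Q$, the weight of a walk $(v_0,\dots,v_k)$ is
$\prod_iQ(v_{i-1},v_i)$, which is $1$ if $k=0$. Call $Q$ \emph{$H$-tame} if the
total weight of all walks is at most $H$. The total weight of the walks from
$u$ to $v$ is then $\Phi(u,v)$, where $\Phi=(I-Q)^{-1}$. Transposes and
principal submatrices $Q_U$ of $Q$ are $H$-tame as well. We put
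$\Phi_U=(I-Q_U)^{-1}$.

Let $h$ be the weight of the walks from $u$ to $v$ that visit $v$ only at their
end. Then $\Phi(u,v)=h\,\Phi(v,v)$ and $\Phi(u,z)\ge h\,\Phi(v,z)$, so
$\Phi(u,v)\Phi(v,z)\le\Phi(v,v)\Phi(u,z)$. The trace of $\Phi$ is at most $H$.
Hence, for every $b\ge0$, the row vector $x=b\Phi$ satisfies
\begin{equation}\label{eq:basic}
x_v\Phi(v,z)\le Hx_z,\qquad x\Phi\le Hx,\qquad xQ\le x .
\end{equation}
Rounding $Q$ down is harmless. If $Q'\le Q\le(1+\eta)Q'$, then
$0\le\Phi-\Phi'=\Phi'(Q-Q')\Phi\le\eta\Phi^2\le\eta H\Phi$.

\begin{lemma}[Additive solver \cite{AJSS,C18}]\label{lem:solver}
Given $H$, an $H$-tame matrix $Q$, a vector $b\ge0$ and $\eta\in(0,1)$, one can
compute $y\ge0$ with $y\le b\Phi\le y+\eta\|b\|_1\one$ in expected time
$m\polylog(mHW/\eta)$.
\end{lemma}

In detail, Theorem~2 of \cite{AJSS}, run with the solver of \cite{C18}, solves
a system in $I-Q^\top$ to relative residual $\eta'$ in time
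$m\polylog(mH/\eta')$ with constant probability. We check the residual and
repeat if necessary. The error is then at most $H\eta'\|b\|_1$. We subtract this
bound, round down to a grid of width $\Theta(\eta\|b\|_1)$, and replace negative
entries by zero. The inputs $Q$ and $b/\|b\|_1$ can first be rounded down to
$O(\log(mH/\eta))$ fixed-point digits, because lowering the entries of $Q$ by at
most $\eta'$ lowers those of $\Phi$ by at most $\eta'H^2$.

The operations inside this solver are the only ones we charge at unit cost.
Everything else is counted in bit operations.

\begin{lemma}[$\bigstar$]\label{lem:bits}
The task of Lemma~\ref{lem:solver} can be performed with an expected number of
$m^{1+o(1)}\polylog(HW/\eta)$ bit operations.
\end{lemma}

\section{Liquid Democracy with Ranked Delegations}

A \emph{delegation graph} is a digraph on delegating voters $N$ and casting
voters $S$, with edge costs $c(e)\in\{1,\dots,W\}$ that express ranks. The
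casting voters are the sinks, and every voter reaches one of them. Let
$\mathcal B^*$ be the set of branchings of minimum total cost. \mbb{} returns
the assignment
\[
A_{v,s}=|\mathcal B^*\cap\mathcal B_{v,s}|\,/\,|\mathcal B^*|
\qquad(v\in N,\ s\in S).
\]
The \emph{voting weight} of $s$ is $1+(\one A)_s$. Products on the other side
are useful too. If $d$ indicates the casting voters who support a proposal,
then $Ad$ tells each delegating voter how much of her weight supports it.

\begin{theorem}\label{thm:main}
Let $b\in\{0,\dots,W\}^N$ and $d\in\{0,\dots,W\}^S$.
\begin{enumerate}
\item[(i)] One can compute $\eps$-approximations of $bA$ and $Ad$ in expected
time $\Ot(m\log(1/\eps))$.
\item[(ii)] One can compute $bA$ and $Ad$ exactly in expected time $\Ot(mn)$,
and hence all of $A$ in expected time $\Ot(mn\min\{|N|,|S|\})$.
\item[(iii)] There are delegation graphs of out-degree two on which the voting
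weights take $\Omega(n^2)$ bits, and $A$ takes $\Omega(n^3)$ bits, when written
as fractions in binary.
\end{enumerate}
\end{theorem}

For inverse polynomial $\eps$, the time in (i) is the size of the input up to
logarithmic factors. By (iii), both bounds in (ii) are optimal up to such
factors when the out-degree is bounded.

\section{Connection to Directed Laplacian Systems}

We derive Theorem~\ref{thm:main} from the following result, whose proof
occupies Sections~\ref{sec:tame}--\ref{sec:precision}.

\begin{theorem}\label{thm:balance}
An $\eps$-approximation of the balancing vector of any strongly connected
weighted digraph can be computed in expected time $\Ot(m\log(1/\eps))$.
\end{theorem}

\begin{corollary}\label{cor:laplace}
Let $L$ be the Laplacian of a weighted digraph in which every node reaches a
sink, and let $b\ge0$. Then $\eps$-approximations of $bL^{-1}$ and
$L^{-1}b^\top$ can be computed in expected time $\Ot(m\log(1/\eps))$.
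\end{corollary}

\begin{proof}
Merge the sinks into one node $\rho$, and add an edge $(\rho,v)$ of weight $b_v$
whenever $b_v>0$. The nodes reachable from $\rho$ induce a strongly connected
graph. Its balancing vector, extended by zeros and restricted to $N$, satisfies
$xL=b$. This proves the first claim.

For the second claim we reverse time, as in \cite{C16}. Let $x=\one L^{-1}$ and
$X=\diag(x)$. The matrix $L'=(XL)^\top$ has row sums $1$. So it is the
Laplacian of the graph with edges $(v,u)$ of weight $x_uw(u,v)$, for $u,v\in N$,
and an edge of weight $1$ from each node to a sink. Moreover,
$(L^{-1}b^\top)^\top=(bX)L'^{-1}$. We have just expressed such a vector as a
balancing vector. By stability, it suffices to know $x$ to relative error
$\eps/(10m)$, and the first claim provides this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Delta=2^{n\ell}\ge|\mathcal B|$ and $w(e)=2^{-\sigma c(e)}$, where
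$\sigma$ is an integer. Divide the numerator and denominator in
Lemma~\ref{lem:tree} by the weight of a min-cost branching. Min-cost branchings
then contribute $1$ each, and all others together contribute at most
$\Delta2^{-\sigma}$. Thus $|A^w_{v,s}-A_{v,s}|\le\Delta2^{-\sigma}$.

Choose the least $\sigma$ with $nW\Delta2^{-\sigma}\le\eps/(10\Delta)$. The
exponents of $w$ are polynomial in $m$, $W$ and $\log(1/\eps)$. By
Corollary~\ref{cor:laplace}, we can compute $\eps/10$-approximations of
$bA^w=(bL^{-1})w_{NS}$ and $A^wd=L^{-1}(w_{NS}d)$. These two vectors differ from
$bA$ and $Ad$ by at most $\eps/(10\Delta)$ in each entry. Every nonzero entry of
$bA$ or $Ad$ is at least $1/\Delta$. Setting all computed values below
$1/(2\Delta)$ to zero therefore proves (i).

The entries of $bA$ and $Ad$ are fractions of value at most $nW$ with
denominator at most $\Delta$. Applying (i) with $\eps=1/(8nW\Delta^2)$ takes
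time $\Ot(mn)$ and gives an additive error below $1/(2\Delta^2)$. This
determines each fraction. It is recovered from a continued fraction expansion
in time $\Ot(n)$ by the fast Euclidean algorithm \cite{GG}. Unit vectors $b$ or
$d$ give the rows or columns of $A$. This proves (ii).

For (iii), let $v_i$ have edges of cost $1$ to $s_i$ and $v_{i+1}$, for
$1\le i\le k$. The casting voters are $s_1,\dots,s_k$ and $v_{k+1}$. Then
$A_{v_i,s_j}=2^{-(j-i+1)}$ for $i\le j$, and the voting weight of $s_j$ is
$2-2^{-j}$. Summing the lengths of the denominators gives the claim.
\end{proof}

\section{Computation for Tame Matrices}\label{sec:tame}

In this section $Q$ is $H$-tame, and we turn the additive error of
Lemma~\ref{lem:solver} into relative error. We first find a sequence of node
sets, called \emph{clusters}, such that almost all walks pass through the
clusters in order, and the solution has comparable entries within each cluster.
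We then move mass along this sequence, using the additive solver inside the
clusters.

\medskip\noindent\textbf{Covering the walks.}
A walk is \emph{covered} by a sequence $(C_1,\dots,C_k)$ if its node sequence
can be cut into $k$ consecutive, possibly empty pieces, the $i$th of which lies
in $C_i$. The \emph{volume} $\mu(U)$ is $|U|$ plus the number of nonzero entries
in the rows of $Q$ indexed by $U$. Thus $\mu(V)=m$. Put
\[
Z=\lceil e^7(7\ell+1)m\rceil,\qquad \Lambda=8ZH^3,\qquad q=(\ell+1)^2+1,
\qquad \Gamma=H^2\Lambda^{2q+2}.
\]
Note that $\log\Gamma=\polylog(mH)$. An ordered pair $(a,z)$ in $U$ is
\emph{far in $U$} if $\Phi_U(a,z)\le2H/\Lambda$. A walk inside $U$ is
\emph{regular in $U$} if it never visits $a$ and later $z$ for such a pair.

\begin{lemma}\label{lem:split}
For nonempty $U\subseteq V$, one can find $U_1,C,U_2\subseteq U$ in expected
time $\mu(U)\polylog(mHW)$ such that
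\begin{enumerate}
\item[(a)] $\mu(U_1),\mu(U_2)\le0.9\mu(U)$ and
$\mu(U_1)+\mu(U_2)\le(1+1/\ell)\mu(U)$;
\item[(b)] $\Phi(u,v)\ge H/\Gamma$ for all $u,v\in C$;
\item[(c)] every walk that is regular in $U$ is covered by $(U_1,C,U_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=\mu(U)$. For $Y\subseteq U$, let $g_Y^+=\one_Y\Phi_U$ and
$g_Y^-=\one_Y\Phi_U^\top$. Whenever we need one of these vectors, we compute it
once, from below, with additive error $\Lambda^{-q-1}$. For $1\le j\le q+1$, let
the ball $B^\pm(Y,j)$ consist of the nodes whose computed value is at least
$\Lambda^{-j}$. The balls grow with $j$. We have $g_Y^\pm\ge\Lambda^{-j}$ inside
$B^\pm(Y,j)$ and $g_Y^\pm<2\Lambda^{-j}$ outside. This has two consequences for
$j\le q$.
\begin{itemize}
\item[(F1)] A regular walk that visits $B^+(Y,j)$ stays in $B^+(Y,j+1)$
afterwards. A regular walk that visits a node outside $B^-(Y,j+1)$ avoids
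$B^-(Y,j)$ afterwards. Indeed, \eqref{eq:basic} gives
$g_Y^+(a)\Phi_U(a,z)\le Hg_Y^+(z)$ and $\Phi_U(a,z)g_Y^-(z)\le Hg_Y^-(a)$, so a
violation would exhibit a far pair.
\item[(F2)] We have $Y\subseteq B^\pm(Y,1)$. If $Y=Y_1\cup Y_2$, then
$B^\pm(Y,j)\subseteq B^\pm(Y_1,j+1)\cup B^\pm(Y_2,j+1)$. This follows from
$\Lambda\ge4$.
\end{itemize}
Draw $h=\lceil25\ln(4m)\rceil$ independent nodes $p_1,\dots,p_h$ of $U$ with
probability proportional to volume.

\emph{Case 1: some sample $p$ has
$\mu(U\setminus B^+(p,q))+\mu(U\setminus B^-(p,q))\le0.9M$.} Return
\[
U_1=U\setminus B^+(p,q),\qquad C=B^+(p,q+1)\cap B^-(p,q+1),\qquad
U_2=U\setminus B^-(p,q).
\]
Then (a) holds. For $u,v\in C$ we have
$\Phi(u,v)\ge\Phi_U(u,p)\Phi_U(p,v)/H\ge H/\Gamma$, which is (b). A regular walk
lies in $U_1$ until it first enters $B^+(p,q)$. By (F1), it then lies in $C$
until it is outside $B^-(p,q+1)$, and from then on it lies in $U_2$. This is
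(c).

\emph{Case 2: there is no such sample.} Then, for one of the two signs, the
average of $\mu(U\setminus B^\pm(p_i,q))$ exceeds $0.45M$. Suppose first that
the sign is minus. Let $Y$ be the set of nodes that lie outside at least $h/4$
of the balls $B^-(p_i,q)$. Since $0.45hM<h\mu(Y)+hM/4$, we have $\mu(Y)>0.2M$.
Start with $j=1$ and repeat the following step, which maintains
$\mu(B^+(Y,j))\ge0.2M$.
\begin{itemize}
\item If $\mu(B^+(Y,j+\ell))\le0.9M$, choose $i\in\{j,\dots,j+\ell-1\}$ with
$\mu(B^+(Y,i+1)\setminus B^+(Y,i))\le M/\ell$. Return
$U_1=U\setminus B^+(Y,i)$, $C=\emptyset$ and $U_2=B^+(Y,i+1)$. Properties (a)
and (b) are immediate, and (c) follows from (F1).
\item Otherwise, if $|Y|\ge2$, divide $Y$ into two halves by cardinality. By
(F2), one half $Y'$ has $\mu(B^+(Y',j+\ell+1))>0.45M$. Replace $(Y,j)$ by
$(Y',j+\ell+1)$.
\item Otherwise, declare failure and start again with a new sample.
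\end{itemize}
There are at most $\ell$ halvings, so $j+\ell\le(\ell+1)^2=q-1$ throughout. If
the sign is plus, exchange the two signs everywhere, and return
$U_1=B^-(Y,i+1)$, $C=\emptyset$ and $U_2=U\setminus B^-(Y,i)$.

Suppose the procedure fails with $Y=\{v\}$ and sign minus. Then the set
$\{z:\Phi_U(v,z)\ge\Lambda^{-(q-1)}\}$ has volume more than $0.9M$, yet at least
$h/4$ samples lie outside it. This set depends only on $v$. By Hoeffding's
inequality, the probability of this event is at most $e^{-0.045h}\le1/(4m)$. A
union bound over nodes and signs shows that a trial fails with probability at
most $1/2$. Each trial makes $O(\ell)$ calls to Lemma~\ref{lem:solver} on $Q_U$
or its transpose.
\end{proof}

\begin{lemma}\label{lem:cover}
In expected time $m\polylog(mHW)$, one can find nonempty clusters
$C_1,\dots,C_k$ such that
\begin{enumerate}
\item[(a)] $\sum_i\mu(C_i)\le Z$;
\item[(b)] if $x=b\Phi$ with $b\ge0$, then $x_u\le\Gamma x_v$ whenever $u$ and
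$v$ share a cluster;
\item[(c)] the walks not covered by $(C_1,\dots,C_k)$ have total weight at most
$1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:split} recursively, starting with $V$. The sequence for $U$
consists of the sequence for $U_1$, then $C$, then the sequence for $U_2$. Empty
sets are omitted. The depth is at most $\log_{10/9}m\le7\ell$, and the sets at
any one depth have total volume at most $(1+1/\ell)^{7\ell}m\le e^7m$. So all
sets of the recursion have total volume at most $Z$. This gives (a) and the
running time. Property (b) follows from Lemma~\ref{lem:split}(b) and
\eqref{eq:basic}.

Consider a walk in $U$ that is not covered by the sequence for $U$. Either it is
not regular in $U$, or it has a piece in $U_1$ or $U_2$ that is not covered by
the sequence for that set. By induction, every uncovered walk has a subwalk that
lies in some set $U$ of the recursion and joins a far pair of $U$. For a fixed
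$U$, the walks with such a subwalk have total weight at most
\[
\sum_{(a,z)\text{ far in }U}\Big(\sum_u\Phi(u,a)\Big)\,\Phi_U(a,z)\,
\Big(\sum_u\Phi(z,u)\Big)\le\frac{2H^3}{\Lambda}=\frac1{4Z}.
\]
There are at most $Z$ such sets, which proves (c).
\end{proof}

A walk with a single node has weight $1$, so every node lies in some cluster.

\medskip\noindent\textbf{Intuition and notation for Algorithm~\ref{alg:sweep}.}
The algorithm keeps an estimate $\hat x$ of $x=b\Phi$ and a residual $r$ of mass
still to be moved. Each pass over the clusters, called a \emph{phase}, halves
the largest residual. There may be many phases, so a phase must skip clusters
with little mass. Once a cluster has received significant mass, all of its
entries are large compared with anything that arrives a few phases later. We
can then close it.

Choose an integer $K=\polylog(mH/\eps)$ such that $\eta=2^{-K}$ satisfies
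$10KZ^2H^3\Gamma\eta\le\eps/2$. In each update, $\hat x$ and $r$ are rounded
down with relative error at most $\eta$, and never below their old values.

\begin{algorithm}[ht]
\caption{Entrywise approximation of $b\Phi$}\label{alg:sweep}
\begin{algorithmic}[1]
\State compute $C_1,\dots,C_k$; set $\hat x\gets0$ and $r\gets b$
\Comment{Lemma~\ref{lem:cover}}
\While{$r\ne0$}
\State $\theta\gets\max_vr_v$
\For{$i=1,\dots,k$}
\If{$r_v\ge\theta/(4ZH)$ for some $v\in C_i$} \Comment{push at $C_i$}
\State compute $y$ from $Q_{C_i}$, $r|_{C_i}$ and $\eta$; extend it by zeros
\Comment{Lemma~\ref{lem:solver}}
\State $\hat x\gets\hat x+y$ and $r\gets r+yQ$
\State if this is the $K$th push at $C_i$, declare its nodes closed
\State set $r_v\gets0$ for all $v\in C_i$ and all closed $v$
\EndIf
\EndFor
\EndWhile
\State \Return $\hat x$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:tame}
For $H$-tame $Q$ and $b\ge0$, Algorithm~\ref{alg:sweep} returns an
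$\eps$-approximation of $x=b\Phi$ in expected time $m\polylog(mHW/\eps)$.
\end{theorem}

\begin{proof}
An exact push at $C=C_i$ would use $y^*=r|_C\Phi_C$ and produce
$r^*=r-y^*(I-Q)$. This vector vanishes on $C$, equals $r+y^*Q$ elsewhere, and
satisfies $y^*+r^*\Phi=r\Phi$. The actual push uses $y\le y^*$ and produces a
residual $r'$ with $0\le r'\le r^*$. Hence neither $r\Phi$ nor $\hat x+r\Phi$
ever increases. In particular, $\hat x$, $r$ and $r^*$ are at most $x$. Within a
phase, all entries of $r$ and $r^*$ are at most $H\theta$.

\emph{Each phase halves $\theta$.} Let $\psi_i(u)$ be the total weight of the
walks from $u$ that are not covered by $(C_i,\dots,C_k)$. Then
$\sum_u\psi_1(u)\le1/4$, $\sum_u\psi_i(u)\le H$ and $\psi_{k+1}\ge\one$.

A suffix of a covered walk is covered, so it is always best to assign the
longest possible prefix to $C_i$. Therefore $\psi_i(u)=\psi_{i+1}(u)$ for
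$u\notin C_i$, while for $u\in C_i$,
\[
\psi_i(u)=\sum_{v\in C_i,\ z\notin C_i}\Phi_{C_i}(u,v)\,Q(v,z)\,\psi_{i+1}(z).
\]
A push at $C_i$ thus gives $r'\cdot\psi_{i+1}\le r^*\cdot\psi_{i+1}=r\cdot\psi_i$.
If $C_i$ is skipped, then $r\cdot\psi_{i+1}\le r\cdot\psi_i+\theta/(4Z)$. The
phase starts with $r\cdot\psi_1\le\theta/4$, and $k\le Z$. So it ends with
$\max_vr_v\le r\cdot\psi_{k+1}\le\theta/2$.

\emph{Running time.} Every phase contains a push, and no cluster is pushed more
than $K$ times. There are at most $KZ$ pushes, on clusters of total volume at
most $KZ$.

To avoid inspecting skipped clusters, keep the nodes in a heap ordered by
residual. A node that reaches the threshold, or is at or above it when a phase
starts, puts the index of its next cluster into a priority queue. We charge this
operation to the update that raised the residual or, at the start of a phase, to
the push that will reset it. Thus a push at $C$ costs
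$\mu(C)\polylog(mHW/\eps)$ in all. Mantissas need $K+O(\ell)$ bits. A push widens
the range of exponents by $O(K+W)$, so exponents have polylogarithmic length.

\emph{Accuracy.} The deficit $x-\hat x-r\Phi$ is initially zero. A push increases
it by $(y^*-y)+(r^*-r')\Phi$, plus at most $\eta x$ from rounding $\hat x$. For
$v\in C$, Lemma~\ref{lem:cover}(b) gives
\[
y^*_v-y_v\le\eta\sum_{u\in C}r_u\le\eta\sum_{u\in C}x_u\le\eta Z\Gamma x_v .
\]
For a node $z\notin C$ that is not closed, $xQ\le x$ then yields
$r^*_z-r'_z\le\eta Z\Gamma x_z+\eta x_z$.

Now let $z$ have been closed by $C_j$, and let $\theta_0$ be the value of
$\theta$ at the first push at $C_j$. Some $u\in C_j$ had
$x_u\ge r_u\ge\theta_0/(4ZH)$, so $x_z\ge\theta_0/(4ZH\Gamma)$. From the $K$th
push at $C_j$ onwards, $\theta\le2\eta\theta_0$. Hence
$r^*_z\le H\theta\le8ZH^2\Gamma\eta\,x_z$.

In all cases, $r^*-r'\le8ZH^2\Gamma\eta\,x$. Since $x\Phi\le Hx$, one push
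increases the deficit by at most $10ZH^3\Gamma\eta\,x$. At termination $r=0$,
and the choice of $K$ gives $(1-\eps/2)x\le\hat x\le x$.
\end{proof}

\section{Removal of Traps}\label{sec:traps}

We now make an arbitrary absorbing chain tame. The outgoing edges of a node $t$
may be replaced by the exit distribution of any sink-free set around $t$,
without changing the absorption probabilities. We choose these sets large enough
that leaving them makes progress, but small enough that the graph stays sparse.

\begin{lemma}\label{lem:traps}
Let every node of the weighted digraph $(G,w)$ reach a sink. In expected time
$m\polylog(mW/\eps)$, one can compute a weighted digraph $(G',w')$ with the same
nodes and sinks and at most $(2\ell^2+1)m$ edges such that
$A^{w'}\approx_\eps A^w$. From every node, its random walk is absorbed after
$2^{O(\ell^3)}$ expected steps.
\end{lemma}

\begin{proof}
Label the nodes by distinct $\ell$-bit strings, and write $t_j$ for the $j$th bit
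of $t$. Put $\beta=1/(10\ell^3)$ and $H_i=(3n/\beta)^i$. We maintain a current
graph, with transition matrix $P$ and random walk $X_0,X_1,\dots$, and a set
$T\supseteq S$ of \emph{terminals}. Let $\tau\ge0$ be the first time at which the
walk is in $T$. After $i$ rounds, the following will hold.
\begin{itemize}
\item[(I1)] $\mathbb E_v[\tau]\le H_i$ for every node $v$.
\item[(I2)] Every current edge $(u,z)$ has a \emph{witness}. This is an edge
$(v,z)$ of $G$ such that the current walk from $v$ visits $u$ by time $\tau$
with probability at least $1-2i\ell\beta$.
\end{itemize}
Initially $T=V$, and each edge is its own witness. While $T\ne S$, we perform
the following round.

\emph{Basins.} By (I1), the restriction of $P$ to $V\setminus T$ is $nH_i$-tame.
For $1\le j\le\ell$ and $a\in\{0,1\}$, let $f_{j,a}(v)$ be the probability that,
starting from $v$, the $j$th bit of $X_\tau$ differs from $a$. On $T$ these
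values are $0$ or $1$. Elsewhere, Lemma~\ref{lem:solver} gives estimates with
$\tilde f_{j,a}\le f_{j,a}\le\tilde f_{j,a}+\beta$. For $t\in T\setminus S$,
define
\[
D_t=\{v:\tilde f_{j,t_j}(v)\le\beta\text{ for all }j\}.
\]
Since $f_{j,0}+f_{j,1}=1>4\beta$, each node passes the test for at most one value
of each bit. So the basins $D_t$ are disjoint and can be read off directly. Also
$D_t\cap T=\{t\}$, and a union bound gives
\begin{equation}\label{eq:basin}
\mathbb P_v[X_\tau=t]\ge1-2\ell\beta\qquad(v\in D_t).
\end{equation}

\emph{Exits.} For $z\notin D_t$, let $\nu_t(z)$ be the probability that the walk
from $t$ first leaves $D_t$ at $z$, and does so before returning to $t$. With
$U=D_t\setminus\{t\}$,
\[
\nu_t(z)=P(t,z)+\sum_{u,v\in U}P(t,u)\,(I-P_U)^{-1}(u,v)\,P(v,z).
\]
As $t$ reaches a sink, $\nu_t\ne0$. The distribution of the first node outside
$D_t$ is proportional to $\nu_t$. Using Theorem~\ref{thm:tame}, compute
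$\tilde\nu_t\approx_\eta\nu_t$ with $\eta=\eps/(4n\ell^2)$. The basins are
disjoint, so this takes nearly linear time for all $t$ together.

\emph{Elimination.} Let $z_t$ maximize $\tilde\nu_t$. Since $z_t\notin D_t$, we
can choose a bit position $j$ with $\tilde f_{j,t_j}(z_t)>\beta$. Call $(j,t_j)$
the \emph{type} of $t$. Let $F$ consist of the nodes of $T\setminus S$ that have
the most frequent type, say $(j,a)$. Replace the outgoing edges of each $t\in F$
by edges with weights $\tilde\nu_t$, and replace $T$ by $T'=T\setminus F$.

Each round removes at least a $1/(2\ell)$ fraction of $T\setminus S$. Since
$ne^{-\ell}<1$, there are at most $2\ell^2$ rounds. It remains to check the
effect of a round.

\emph{Absorption probabilities.} With the exact weights $\nu_t$, the new walk
could be obtained from the old one by skipping ahead, whenever it is at a node
$t\in F$, to its exit from $D_t$. It would end in the same sink. The weights
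$\tilde\nu_t$ have the same support, so every node still reaches a sink. By
stability, each round changes the absorption probabilities by a factor of at
most $e^{2n\eta}$. Over all rounds, the factor is at most $e^\eps$.

\emph{Invariant (I1).} Only the edges of terminals have changed, so the law of
the walk up to time $\tau$ is unchanged. From $t\in F$, the new walk moves to
$z_t$ with probability at least $1/n$. From there, with probability more than
$\beta$, the first node of $T$ that it meets has $j$th bit different from $a$,
and so lies in $T'$. Let $h$ be the largest expected time to reach $T'$ from a
node of $F$. It is finite, and $h\le1+H_i+(1-\beta/n)h$. From an arbitrary node,
the expected time is therefore at most $H_i+(1+H_i)n/\beta\le H_{i+1}$.

\emph{Invariant (I2) and sparsity.} Unchanged edges keep their witnesses. A new
edge $(t,z)$ comes from a current edge $(u,z)$ with $u\in D_t$. Let $(v,z)$ be
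the witness of that edge. By the Markov property and \eqref{eq:basin},
\[
\mathbb P_v[X_\tau=t]\ge(1-2i\ell\beta)(1-2\ell\beta)\ge1-2(i+1)\ell\beta\ge0.6 .
\]
So $(v,z)$ is a witness for $(t,z)$. Moreover, $v$ determines $t$, because this
probability exceeds $1/2$. Distinct new edges of one round thus have distinct
witnesses, and the round creates at most $m$ edges.

Finally, $\log H_i=O(\ell^3)$ in all rounds. A nonzero $\nu_t(z)$ is at least a
product of at most $n$ transition probabilities. Hence a round lengthens the
exponents by $O(\ell)$ bits, and they stay polylogarithmically long. This gives
the running time.
\end{proof}

\begin{corollary}\label{cor:low}
An $\eps$-approximation of the balancing vector of a strongly connected weighted
digraph can be computed in expected time $m\polylog(mW/\eps)$.
\end{corollary}

\begin{proof}
Let $R\ge1$ be such that all weights lie in $[1/R,R]$. Give each node $v$ an edge
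of weight $\lambda$ to a new sink $v'$, where $\lambda$ is the largest power of
two below $\eps(nR^2)^{-n}/4$. The branchings that use exactly one new edge and
connect $\rho$ to $v'$ have total weight $\lambda w(\mathcal T_v)\ge\lambda R^{-n}$.
The branchings that use at least two new edges have total weight at most
$\lambda^2(nR)^n\le(\eps/4)\lambda R^{-n}$. By Lemma~\ref{lem:tree}, the ratio of
the probabilities that the walk from $\rho$ is absorbed at $v'$ and at $\rho'$ is
an $\eps/4$-approximation of $x_v$.

Apply Lemma~\ref{lem:traps} with error $\eps/10$. The resulting transition
matrix, restricted to the non-sinks, is $2^{O(\ell^3)}$-tame. The absorption
probabilities from $\rho$ are now obtained from Theorem~\ref{thm:tame}, with
$b=\one_\rho$ and error $\eps/10$, followed by one multiplication with the
transition probabilities into the sinks.
\end{proof}

\section{Computation to High Precision}\label{sec:precision}

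Corollary~\ref{cor:low} proves Theorem~\ref{thm:balance} for inverse polynomial
$\eps$. To go further we use iterative refinement. The Laplacian is too badly
conditioned for this, so we measure the residual on the cuts of a maximum
spanning tree. In this section, all norms are maximum norms.

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
Fix a power of two $t\in[1/(200n),1/(100n)]$, and put $\delta=t/(100m)$. Compute
$x^0\approx_\delta x$ with $x^0_\rho=1$ by Corollary~\ref{cor:low}. The weights
$f(u,v)=x^0_uw(u,v)$ have the balancing vector $\xi$ with $\xi_v=x_v/x^0_v$, and
$\xi\approx_\delta\one$. It suffices to find $\xi$ to additive error $\eps/4$.

Ignoring directions, let $J$ be a spanning tree that maximizes the sum of the
weights $f$. For $e\in J$, let $U_e$ be the component of $J-e$ that contains the
tail of $e$. Define a linear map $\M:\mathbb R^V\to\mathbb R^J$ by
\[
(\M y)_e=\frac1{f(e)}\Bigg(\sum_{u\in U_e,\ v\notin U_e}y_uf(u,v)
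-\sum_{u\notin U_e,\ v\in U_e}y_uf(u,v)\Bigg).
\]
Every edge across this cut has weight at most $f(e)$. Hence
$\|\M y\|\le m\|y\|$. Also $\M\xi=0$.

\emph{An approximate inverse.} Let $\phi\in\mathbb R^J$ with $\|\phi\|\le1$.
Multiply the weight of each $e\in J$ by $1-t\phi_e$, and let $\xi^\phi$ be the
new balancing vector. By stability, $\xi^\phi\approx_{4nt}\xi$, so
$\|\xi^\phi-\one\|\le0.05$. The only tree edge across the cut of $e=(u,v)$ is $e$
itself. Flow conservation on that cut therefore reads
\[
(\M\xi^\phi)_e=t\,\phi_e\,\xi^\phi_u .
\]
In time $\Ot(m)$, compute $\tilde\xi\approx_\delta\xi^\phi$ with
$\tilde\xi_\rho=1$, and put $y=(\tilde\xi-\one)/t$. This vector differs from
$(\xi^\phi-\xi)/t$ by at most $3\delta/t$. Consequently,
\begin{equation}\label{eq:inverse}
y_\rho=0,\qquad\|y\|\le12n,\qquad\|\M y-\phi\|\le0.05+3m\delta/t\le1/4 .
\end{equation}
Repeating this on the rescaled residuals shows that every $\phi$ has a preimage
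$y$ with $y_\rho=0$ and $\|y\|\le16n\|\phi\|$. Both spaces have dimension $n-1$,
so this preimage is unique. Thus
\begin{equation}\label{eq:cond}
\|y\|\le16n\|\M y\|\qquad\text{whenever }y_\rho=0 .
\end{equation}

\emph{Evaluating $\M$.} We claim that, for $\|y\|\le20n$, the vector $\M y$ can
be computed to additive error $2^{-p}$ in time $\Ot(mp)$. Put
$p'=p+\lceil\log_2(100mn)\rceil$. Say that an edge $e$ has \emph{level} $i$ if
$2^{ip'}\le f(e)<2^{(i+1)p'}$.

For the tree edges of level $i$, keep only the edges of levels $i$ and $i-1$.
Replace their flows $y_uf(u,v)$ by multiples of $2^{(i-1)p'}$, with an error of
at most one such unit. These multiples have $O(p')$ bits. No edge of a higher
level crosses the cuts in question. Each rounded or omitted edge contributes an
error of at most $20n2^{-p'}$ to $(\M y)_e$.

Add each rounded flow at the tail of its edge and subtract it at the head. The
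sum of these values over $U_e$ is exactly the rounded net flow across the cut. In
a depth-first order of $J$, either $U_e$ or its complement is an interval. So we
sort the endpoints of the kept edges in this order, form prefix sums, answer each
tree edge of level $i$ by binary search, and divide by $f(e)$. Each edge is kept
for at most two levels, which proves the claim.

\emph{Refinement.} For every power of two $p$, we construct a procedure that,
given $\|\phi\|\le1$, returns $y$ with $y_\rho=0$ and $\|\M y-\phi\|\le2^{-p-1}$.
By \eqref{eq:cond}, such a vector has $\|y\|\le20n$. For $p=1$, use
\eqref{eq:inverse}. For $2p$, proceed as follows.
\begin{enumerate}
\item Apply the procedure for $p$ to $\phi$, and call the result $y_1$.
\item Compute $\phi'=2^{p+1}(\phi-\M y_1)$ to additive error $2^{-p-2}$, and clip
its entries to $[-1,1]$.
\item Apply the procedure for $p$ to $\phi'$, and call the result $y_2$. Return
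$y=y_1+2^{-p-1}y_2$.
\end{enumerate}
Then $\|\M y-\phi\|\le2^{-p-1}(2^{-p-1}+2^{-p-2})=\frac34\,2^{-2p-1}$. The slack
allows us to round $y$ to $O(p+\ell)$ bits. Only that many leading bits of
$\phi$ and $f$ are read. The running time satisfies
$\mathrm{time}(2p)=2\,\mathrm{time}(p)+\Ot(mp)$, so it is $\Ot(mp)$.

Finally, $\xi-\one$ vanishes at $\rho$, and $\M(\xi-\one)=-\M\one$ has norm at
most $2m\delta<1/2$. Evaluate $-\M\one$ to error $2^{-p}$ and apply the
procedure to it. By \eqref{eq:cond}, we obtain $\xi-\one$ to additive error
$24n2^{-p}$. Taking $p=\Theta(\log(m/\eps))$ completes the proof.
\end{proof}

\section{Concluding Remarks}

The voting weights of \mbb{} can be approximated in about the time needed to
read the delegations. The same holds for any one label of the directed power
watershed, and for the stationary distribution of any irreducible Markov chain.

Several questions remain. Our exact bounds are shown to be optimal only for
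sparse graphs; on dense graphs, methods based on fast matrix multiplication may
do better. The hidden powers of $\log m$ are large, and we make no claim of
practical speed. We have not derandomized Lemma~\ref{lem:split}. Finally, we do
not know whether a uniformly random min-cost branching can be sampled in nearly
linear time.

\appendix
\section{Missing Proof of Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:bits}]
We use the following result of \cite{GNY}, which builds on \cite{C17}. Consider
an invertible matrix with integer entries in $[-U,U]$, nonpositive off-diagonal
entries, nonnegative row sums and condition number at most $\kappa$. Let $d$ be a
right-hand side with entries in $\{0,\dots,U\}$, and let $T$ be a cut-off
parameter. With high probability, their algorithm $\eps$-approximates a set of
solution entries that includes all entries of size at least
$(nU)^{-(T+1)}\|d\|_1$, and it returns zero elsewhere. It uses
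$m^{1+o(1)}T\polylog(U\kappa/\eps)$ bit operations. In particular, it is an
additive solver for matrices of this form.

We reduce to this case by the scaling scheme of \cite{AJSS}. Assume that $H$ is a
power of two, and round the input as after Lemma~\ref{lem:solver}. Put
$M_\alpha=(1+\alpha)I-Q^\top$ for $0\le\alpha\le4H$. Then $M_\alpha^{-1}\ge0$ and
$\|M_\alpha^{-1}\|_\infty\le H$. Call a vector $p$ a \emph{scaling for $\alpha$}
if $\frac12\one\le M_\alpha p\le\frac32\one$. Its entries then lie between
$1/(2+2\alpha)$ and $3H/2$. After clearing denominators, $M_\alpha\diag(p)$ has
the above form, with condition number $\mathrm{poly}(mH)$. So a scaling lets us
apply $M_\alpha^{-1}$ to nonnegative vectors with any additive error
$(\eta/mH)^{O(1)}$ in the claimed time.

For $\alpha=4H$, the vector $\one/\alpha$ is a scaling. To halve $\alpha$, use
\[
M_{\alpha/2}^{-1}=\sum_{k\ge0}\Big(\frac\alpha2M_\alpha^{-1}\Big)^kM_\alpha^{-1}.
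\]
The vector $p_0=M_0^{-1}\one$ has entries in $[1,H]$ and satisfies
$\alpha M_\alpha^{-1}p_0\le p_0$. Hence the $k$th power in this series has norm
at most $H2^{-k}$. It follows that $O(\log(mH))$ terms, each computed with
polynomially small error, approximate $M_{\alpha/2}^{-1}\one$ well enough to give
a scaling for $\alpha/2$.

After $O(\log H)$ halvings we have $\alpha\le1/(2H)$, and so
$\|\alpha M_\alpha^{-1}\|_\infty\le1/2$. The series
$M_0^{-1}=\sum_{k\ge0}(\alpha M_\alpha^{-1})^kM_\alpha^{-1}$ now yields
$M_0^{-1}b^\top=(b\Phi)^\top$ to the required accuracy after $O(\log(mH/\eta))$
terms. As before, we check the residual, repeat on failure, and round down.
\end{proof}

\end{document}
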